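\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{organization*}{Organization}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\title{A packing inequality for Legendrian links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many Legendrian knots fit into a closed contact three-manifold without creating a short Reeb chord. We show that a Legendrian link with $N$ components, whose length and curvature are at most $K$, has a chord of length $O(\sqrt{\log K/N})$. This is sharp up to the logarithm. The proof uses linear Hodge theory and involves neither gauge theory nor pseudo-holomorphic curves.
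\end{abstract}

\section{Introduction}

\subsection{Reeb chords and packing}
Let $Y$ be a closed connected three-manifold with a smooth contact form $\lambda$. Write $\xi=\ker\lambda$, and let $R$ be the Reeb vector field, with flow $\psi_t$. A \emph{Reeb chord} of a Legendrian link $\Lambda$ is a trajectory of $R$, of positive duration, with both endpoints on $\Lambda$. The duration is called its \emph{length}. We write $\tau(\Lambda)$ for the length of the shortest chord, with $\tau(\Lambda)=\infty$ if there is none.

Arnold's chord conjecture \cite{Ar1}, in its usual form, says that $\tau(\Lambda)<\infty$. Mohnke \cite{Mo} proved it for boundaries of subcritical Stein manifolds, with a bound independent of $\Lambda$. Hutchings and Taubes \cite{HT1,HT2} proved it for all closed three-manifolds, using embedded contact homology and Seiberg--Witten theory. Colin, Hryniewicz and Rechtman \cite{CHR} found infinitely many chords when the flow has a Birkhoff section.

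These results do not address the following \emph{Legendrian packing problem}: must a link with many components have a very short chord, and if so, how short? A volume count shows that some components come close to each other. It does not produce a trajectory joining them.

This is the contact counterpart of the Lagrangian packing problem of Polterovich and Shelukhin \cite{PS}; see also \cite{HK,BCC}. The closest results on the contact side concern spheres. Cant \cite{Ca} uses a packing inequality to bound the shortest chord of a pair of Legendrians. Opshtein and Schlenk \cite{OS} construct Legendrian graphs such that every Legendrian knot has a short chord to itself or to the graph. We know of no earlier bound that improves to zero with the number of components, even on the round three-sphere.

\subsection{The main theorem}
Fix a Riemannian metric on $Y$. The \emph{complexity} of a smooth link $\Lambda$ is
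$$K(\Lambda):=2+\operatorname{length}(\Lambda)+\max_\Lambda|\text{geodesic curvature}|.$$
A different metric changes $K(\Lambda)$ by a bounded factor. The complexity does not measure how close different strands come to one another.

\begin{theorem}\label{thm:main}
Let $(Y,\lambda)$ be a closed connected contact three-manifold with a Riemannian metric. There is a constant $C$ such that every Legendrian link $\Lambda\subset Y$ with $N\geq1$ components satisfies
\begin{equation}\label{eq:main}
\tau(\Lambda)\leq C\sqrt{\frac{\log K(\Lambda)}{N}}.
\end{equation}
\end{theorem}

Equivalently, a link with no chord of length at most $T$ has $O(T^{-2}\log K(\Lambda))$ components. We make no assumption of nondegeneracy, tightness or fillability, and none on the knot types or homology classes of the components. The power of $N$ cannot be improved.

\begin{proposition}\label{prop:sharp}
There is a constant $C$ such that, for every $N\geq 1$, some Legendrian link $\Lambda\subset Y$ with $N$ components has $K(\Lambda)\leq CN^{3/4}$ and $\tau(\Lambda)\geq C^{-1}N^{-1/2}$.
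\end{proposition}

Thus, among $N$-component links of complexity at most $N^a$, with $a\geq1$ fixed, the largest possible value of $\tau$ is $N^{-1/2+o(1)}$.

\begin{remark}
Theorem \ref{thm:main} solves the packing problem only up to the factor $\sqrt{\log K}$, which we have not been able to remove. It forces $\tau\to0$ for any sequence of links whose complexity is subexponential in $N$. The finiteness of $\tau(\Lambda)$ is due to Hutchings and Taubes. We do not use their theorem, so the case $N=1$ also gives a proof of it without Seiberg--Witten theory.
\end{remark}

As in \cite{PS}, a packing bound implies a recurrence statement. The following is a Legendrian analogue of Lagrangian Poincar\'e recurrence \cite{GG}. For a diffeomorphism $\phi$ of $Y$, let $\Gamma_N(\phi):=\max_{|k|\leq N}\sup_Y\|d\phi^k\|$.

\begin{corollary}\label{cor:recurrence}
Let $\phi$ be a contactomorphism of $(Y,\xi)$ and let $\Lambda$ be a Legendrian knot. For each $N\geq2$, either two of the knots $\Lambda,\phi(\Lambda),\dots,\phi^{N-1}(\Lambda)$ meet, or their union has a chord of length at most
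$$C(\phi,\Lambda)\sqrt{\frac{\log(N\Gamma_N(\phi))}{N}}.$$
If $\phi^*\lambda=\lambda$ and $\log\Gamma_N(\phi)=o(N)$, then for every $\eps>0$ there are infinitely many $k>0$ such that $\phi^k(\Lambda)$ meets $\bigcup_{|t|\leq\eps}\psi_t(\Lambda)$.
\end{corollary}

\subsection{Ideas of the proof}
Suppose that $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_N$ has no chord of length at most $3T$. Its components then sweep out disjoint annuli under the flow. To functions $\chi_1,\dots,\chi_N$ supported in $[0,T]$ we associate the exact one-dimensional current
$$j_\chi=\sum_i\int\chi_i'(t)\,[\psi_t(\Lambda_i)]\,dt.$$
We estimate a weak norm of $j_\chi$ in two ways.

For the upper bound, we use that $j_\chi$ has zero helicity, or average self-linking, in the sense of \cite{Ar2}. Write a primitive of $j_\chi$ as $h\lambda+\beta$ with $\beta(R)=0$. Because $j_\chi$ is tangent to $\xi$, the function $h$ is determined by $d\beta$. This is the relation behind Rumin's complex \cite{Ru}. The helicity then equals
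$$-\int_Yh^2\,\lambda\wedge d\lambda+\int_Y\beta\wedge\lambda\wedge\Lie_R\beta.$$
For currents that vary slowly along the flow, the first term dominates once finitely many linear conditions are imposed. The number of conditions does not depend on the link. If $NT^2$ is large, we can satisfy them with a nearly band-limited $\chi$, and then $j_\chi$ must be exponentially small. Linking of Legendrian currents was related to chords in a different way by Dang and Rivi\`ere \cite{DR}, for geodesic flows of negatively curved surfaces.

For the lower bound, we show that a very small $j_\chi$ gives a function on the complement of the annuli that has a level set transverse to $R$. That level set has positive $d\lambda$-area. Its boundary lies on the annuli, where $\lambda$ is exact, and this contradicts Stokes' theorem. The resulting lower bound is polynomial in $1/K(\Lambda)$, however thin the gaps between the annuli are.

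Comparing the two bounds proves the theorem. The scheme resembles the use of auxiliary functions in transcendence theory.

\subsection{Further directions}
We expect that the logarithm is unnecessary.

\begin{conjecture}\label{conj}
There is a constant $C=C(Y,\lambda)$ such that every Legendrian link with $N$ components satisfies $\tau(\Lambda)\leq CN^{-1/2}$.
\end{conjecture}

The case $N=1$ is the question of uniformity raised by Shelukhin \cite{Sh}, which Theorem \ref{thm:main} does not answer. In our argument the logarithm arises because a function of compact support can be band-limited only up to an exponentially small error. It would also be interesting to replace the growth condition in Corollary \ref{cor:recurrence} by the vanishing of topological entropy.

\begin{organization*}
Section \ref{sec:annuli} describes the annuli and defines the currents $j_\chi$. Section \ref{sec:hodge} proves the inequality coming from helicity. Section \ref{sec:upper} uses it to construct an exponentially small current. Section \ref{sec:lower} proves the polynomial lower bound. Section \ref{sec:proof} deduces the results stated above.
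\end{organization*}

\section{Reeb annuli and their currents}\label{sec:annuli}

\subsection{Conventions}
Orient $Y$ by $\mu:=\lambda\wedge d\lambda$. Fix a complex structure $J$ on $\xi$ compatible with $d\lambda$, and set $JR=0$. It suffices to prove Theorem \ref{thm:main} for the metric
$$g:=\lambda\otimes\lambda+d\lambda(\cdot,J\cdot).$$
The letter $C$ denotes a positive constant that depends only on $(Y,\lambda,J)$ and may change from one occurrence to the next.

By a \emph{chart at $q\in Y$} we mean coordinates $(x,y,z)$ centered at $q$, defined on a ball of fixed radius, in which $\lambda=dz-y\,dx$. Thus $R=\partial_z$ and $\mu=dx\wedge dy\wedge dz$. We obtain all our charts from one finite Darboux atlas, by composing with the $\lambda$-preserving lifts of translations and rotations of the $(x,y)$-plane. The charts and their inverses are then uniformly bounded in every $C^k$ norm. In a chart we write $Q_r:=\{|x|,|y|,|z|<r\}$.

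Until the end of Section \ref{sec:lower}, we fix an oriented Legendrian link $\Lambda=\Lambda_1\sqcup\dots\sqcup\Lambda_N$ and a number $T>0$ with
$$3T<\tau(\Lambda).$$
We put
$$X:=K(\Lambda)+e^T+1/T.$$
Since $X\geq3$, constant factors can be absorbed into a bound of the form $X^C$.

\subsection{The annuli}
The map $(a,t)\mapsto\psi_t(a)$ embeds $\Lambda\times[-T,2T]$ into $Y$. Denote its image by $\widehat A$, and let $A\subset\widehat A$ be the image of $\Lambda\times[0,T]$. We regard $t$ as a function on $\widehat A$, so that $\lambda|_{\widehat A}=dt$.

The components of $\widehat A$ have disjoint tubular neighborhoods with coordinates $(\theta,p,t)\in S^1\times(-p_0,p_0)\times[-T,2T]$ in which
\begin{equation}\label{eq:tube}
\lambda=dt+p\,d\theta,\qquad \widehat A=\{p=0\}.
\end{equation}
To see this, take a thin annulus containing $\Lambda_i$ and transverse to $R$. Choose coordinates on it with $d\lambda=dp\wedge d\theta$ and $\Lambda_i=\{p=0\}$. As $\Lambda_i$ is Legendrian, $\lambda-p\,d\theta=du$ for a function $u$ vanishing on $\Lambda_i$. Move the annulus by the flow for time $-u$, and then sweep it out by the flow. We will not need any lower bound on $p_0$.

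The next lemma gives a description of $A$ with quantitative control.

\begin{lemma}\label{lem:sheets}
There are numbers $X^{-C}\leq\eta\leq1$ and $1\leq n\leq X^C$ with the following property. At every $q\in Y$ there are a chart and functions $f_1<\dots<f_k$ on $[-\eta,\eta]$, with $0\leq k\leq n$ and $|f_l'|\leq1$, such that the \emph{sheets}
$$S_l:=\{y=f_l(x),\ |x|\leq\eta,\ |z|\leq\eta\}$$
are contained in $\widehat A$ and cover $A\cap Q_\eta$. On $S_l$ we have $t=z-u_l(x)$, where $u_l'=f_l$.
\end{lemma}

\begin{proof}
The first two derivatives of $\psi_t$ are bounded by $Ce^{C|t|}$. Hence, for $|t|\leq2T$, the link $\psi_t(\Lambda)$ has length and curvature at most $X^C$. In particular $\widehat A$ has area at most $X^C$. Let $\delta$ be a sufficiently large negative power of $X$, and let $\eta$ be a sufficiently small constant multiple of $\delta$.

Take any chart at $q$. Consider a point $a\in A$ within Euclidean distance $10\eta$ of the origin, say $a\in\psi_t(\Lambda)$ with $t\in[0,T]$. Near $a$, this Legendrian curve projects to an immersed curve in the $(x,y)$-plane of curvature at most $X^C$. Let $\ell_a$ be the arc of the projected curve that extends for length $\delta$ on both sides of the projection of $a$. By the choice of $\delta$, its direction varies by at most $1/100$. Along its lift we have $|z|\leq C\delta\ll T$, so
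$$\ell_a\times[-\delta,\delta]\subset\widehat A\setminus\partial\widehat A.$$

Since $\widehat A$ is embedded, two arcs $\ell_a$ and $\ell_b$ coincide near any point that is interior to both. If their tangent lines at the midpoints made an angle of at least $1/10$, the arcs would cross transversely, because $\eta\ll\delta$. So, after rotating the chart, all these arcs contain graphs over $[-\eta,\eta]$ of slope at most $1$. Two such graphs agree on an open and closed set, so they are equal or disjoint. These are the functions $f_l$.

The sheets are disjoint and have area at least $\eta^2/C$, which bounds their number by $X^C$. Finally, $dt=\lambda=dz-f_l\,dx$ on $S_l$.
\end{proof}

\subsection{The currents}

\begin{definition}
A \emph{profile} is a tuple $\chi=(\chi_1,\dots,\chi_N)$ of real $C^1$ functions on $\R$ supported in $[0,T]$. Its \emph{current} is the linear functional on $1$-forms
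$$j_\chi(\gamma):=\sum_{i=1}^N\int_\R\chi_i'(t)\Big(\int_{\psi_t(\Lambda_i)}\gamma\Big)dt.$$
We set $\|j_\chi\|:=\sup\{j_\chi(\gamma):\gamma\text{ smooth},\ \|d\gamma\|_{L^2}\leq1\}$ and $\|\chi^{(k)}\|_\infty:=\max_i\sup|\chi_i^{(k)}|$.
\end{definition}

The current $j_\chi$ vanishes on closed forms, because $\int\chi_i'=0$. It vanishes on all functional multiples of $\lambda$, because the curves $\psi_t(\Lambda_i)$ are Legendrian. If $\chi$ is of class $C^{k+1}$, a change of variables gives
\begin{equation}\label{eq:derivative}
\frac{d^k}{dt^k}\,j_\chi(\psi_t^*\gamma)=(-1)^k\,j_{\chi^{(k)}}(\psi_t^*\gamma).
\end{equation}

\begin{lemma}\label{lem:trace}
The current $j_\chi$ extends continuously to $1$-forms in the Sobolev space $H^1$, and $\|j_\chi\|\leq X^C\|\chi'\|_\infty$.
\end{lemma}

\begin{proof}
In a cube $Q_\eta$ from Lemma \ref{lem:sheets}, integration along the $y$-direction gives
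$$\int_{S_l\cap Q_\eta}|\gamma|\leq C\int_{Q_\eta}\big(\eta^{-1}|\gamma|+|\nabla\gamma|\big).$$
Cover $Y$ by at most $X^C$ such cubes. Summing, we get $|j_\chi(\gamma)|\leq X^C\|\chi'\|_\infty\|\gamma\|_{H^1}$. Since $j_\chi$ vanishes on closed forms, we may replace $\gamma$ by its coexact part, whose $H^1$ norm is at most $C\|d\gamma\|_{L^2}$.
\end{proof}

\section{An inequality from helicity}\label{sec:hodge}

\subsection{Rescaled metrics}
To obtain the correct power of $N$, we work with rescaled contact forms. For $s\geq1$ let
$$\lambda_s:=s\lambda,\qquad R_s:=R/s,\qquad g_s:=\lambda_s\otimes\lambda_s+d\lambda_s(\cdot,J\cdot).$$
The volume form of $g_s$ is $\mu_s=\lambda_s\wedge d\lambda_s=s^2\mu$. Write $\|\cdot\|_s$ and $\langle\cdot,\cdot\rangle_s$ for its $L^2$ norm and inner product, and set
$$\|j_\chi\|_s:=\sup\{j_\chi(\gamma):\|d\gamma\|_s\leq1\}.$$
Every $2$-form can be written as $\Omega=\lambda\wedge\iota_R\Omega+f\,d\lambda$, and then $\|\Omega\|_s^2=s^{-1}\|\iota_R\Omega\|_1^2+\|f\|_1^2$. Therefore
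\begin{equation}\label{eq:compare}
\|j_\chi\|\leq\|j_\chi\|_s\leq s^{1/2}\|j_\chi\|.
\end{equation}

The flow preserves $\lambda$, $\mu$ and the splitting $TY=\R R\oplus\xi$, and $g_s$ is a constant multiple of $g$ on $\xi$. So there is a constant $c>0$, independent of $s$, such that
\begin{equation}\label{eq:growth}
|\langle\psi_t^*\omega,\psi_t^*\omega'\rangle_s-\langle\omega,\omega'\rangle_s|\leq(e^{c|t|}-1)\|\omega\|_s\|\omega'\|_s
\end{equation}
for all forms $\omega,\omega'$ of the same degree. In particular $\|\psi_t^*\omega\|_s\leq e^{c|t|}\|\omega\|_s$. We fix this $c$ from now on.

\begin{lemma}\label{lem:count}
For $E\geq1$, let $V_{s,E}$ be the span of the eigenforms of the Hodge Laplacian of $g_s$ on $1$-forms with eigenvalue at most $E$. Then $\dim V_{s,E}\leq C(E)s^2$ for all $s\geq1$.
\end{lemma}

\begin{proof}
Precompose the parametrization given by a chart at $q$ with $(x,y,z)\mapsto(x/\sqrt s,y/\sqrt s,z/s)$. The metric $g_s$ becomes $(dz-y\,dx)^2$ plus a positive quadratic form in $dx,dy$, whose coefficients are those for $g$ evaluated at $(x/\sqrt s,y/\sqrt s,z/s)$. On a ball of fixed radius, these metrics are positive and bounded in every $C^k$, uniformly in $s$ and $q$.

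For $\omega\in V_{s,E}$ we have $\|\Delta\omega\|_s\leq E\|\omega\|_s$. The interior $H^2$ estimate and the Sobolev embedding give $|\omega(q)|\leq C(E)\|\omega\|_s$. So an orthonormal basis $\{\omega_i\}$ of $V_{s,E}$ satisfies $\sum_i|\omega_i(q)|^2\leq3C(E)^2$ at every $q$. Now integrate against $\mu_s=s^2\mu$.
\end{proof}

\subsection{The potential of a current}
Fix $s\geq1$ and a profile $\chi$ of class $C^2$. By the Riesz representation theorem there is a unique $L^2$ $1$-form $\alpha$, orthogonal for $g_s$ to all closed $L^2$ forms, such that
\begin{equation}\label{eq:potential}
\int_Y\alpha\wedge d\gamma=j_\chi(\gamma)\qquad\text{for all }\gamma\in H^1.
\end{equation}
We call $\alpha$ the \emph{potential} of $j_\chi$. It depends linearly on $\chi$ and satisfies $\|\alpha\|_s=\|j_\chi\|_s$. In the sense of distributions,
$$d^*\alpha=0,\qquad\lambda\wedge d\alpha=0.$$
Here $d^*$ is taken with respect to $g_s$, and the second equation holds because $j_\chi$ vanishes on multiples of $\lambda$.

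\begin{lemma}\label{lem:lie}
The Lie derivative $\Lie_R\alpha$ is in $L^2$, and $\|\Lie_R\alpha\|_s\leq\|j_{\chi'}\|_s+c\|j_\chi\|_s$.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto the complement of the closed $L^2$ forms. Then $P\psi_t^*\alpha$ is the potential of the current $\gamma\mapsto j_\chi(\psi_{-t}^*\gamma)$. By \eqref{eq:derivative},
$$\|P\psi_t^*\alpha-\alpha\|_s\leq|t|e^{c|t|}\|j_{\chi'}\|_s.$$
If $\zeta$ is closed, so is $\psi_{-t}^*\zeta$, and hence $\langle\alpha,\psi_{-t}^*\zeta\rangle_s=0$. Applying \eqref{eq:growth} to this pair gives
$$\|(1-P)\psi_t^*\alpha\|_s\leq(e^{c|t|}-1)e^{c|t|}\|\alpha\|_s.$$
Add the two estimates, divide by $|t|$, and let $t\to0$.
\end{proof}

Now decompose
$$\alpha=h\lambda_s+\beta,\qquad\beta(R)=0.$$
This decomposition is orthogonal and commutes with $\Lie_R$.

\begin{lemma}\label{lem:elliptic}
We have
\begin{equation}\label{eq:dbeta}
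d\beta=\lambda_s\wedge\Lie_{R_s}\beta-h\,d\lambda_s,\qquad d^*\beta=R_sh.
\end{equation}
Consequently $\beta\in H^1$, and $\|d\beta\|_s^2+\|d^*\beta\|_s^2=\|h\|_s^2+\|\Lie_{R_s}\alpha\|_s^2$.
\end{lemma}

\begin{proof}
Cartan's formula gives $\iota_{R_s}d\beta=\Lie_{R_s}\beta$. The equation $\lambda_s\wedge d\alpha=0$ gives $\lambda_s\wedge d\beta=-h\mu_s$. These two identities determine $d\beta$. The vector field $R_s$ is dual to $\lambda_s$ and has zero divergence, so $d^*(h\lambda_s)=-R_sh$. Together with $d^*\alpha=0$, this gives the second formula. By Lemma \ref{lem:lie}, both $d\beta$ and $d^*\beta$ are in $L^2$, so $\beta\in H^1$ by ellipticity. The norm identity follows because the two terms in $d\beta$ are orthogonal and $|\lambda_s|=|d\lambda_s|=1$.
\end{proof}

\subsection{Vanishing of the helicity}
The next lemma uses both the absence of chords and the normal form \eqref{eq:tube}.

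\begin{lemma}\label{lem:helicity}
We have $\int_Y\alpha\wedge d\beta=0$. Consequently,
\begin{equation}\label{eq:helicity}
\|h\|_s^2\leq\|\beta\|_s\,\|\Lie_{R_s}\beta\|_s.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:potential}, the first claim says that $j_\chi(\beta)=0$. Work in the coordinates \eqref{eq:tube} around the $i$-th annulus. Choose $b\in C_c^\infty((1,2))$ with integral $1$, and put $b_r(p):=r^{-1}b(p/r)$. For small $r>0$, the form $\gamma_r:=\chi_i(t)b_r(p)\,dp$ has support disjoint from $A$. So $j_\chi(\gamma_r)=0$, and \eqref{eq:potential} becomes
$$\int\big(sph+\beta(\partial_\theta)\big)\chi_i'(t)\,b_r(p)\,d\theta\,dp\,dt=0.$$
Let $r\to0$. The first term tends to zero, because $h\in L^2$ and $\|pb_r\|_{L^2}=O(r^{1/2})$. Since $\beta\in H^1$, its trace on $\{p=\text{const}\}$ depends continuously on $p$ in $L^2$. We obtain
$$\int_{\{p=0\}}\beta(\partial_\theta)\,\chi_i'(t)\,d\theta\,dt=0.$$
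Up to sign this is the $i$-th summand of $j_\chi(\beta)$, so $j_\chi(\beta)=0$.

Next, $\beta\wedge d\lambda_s=0$ because its contraction with $R$ vanishes. By \eqref{eq:dbeta},
$$\alpha\wedge d\beta=-h^2\mu_s+\beta\wedge\lambda_s\wedge\Lie_{R_s}\beta.$$
Integrating and applying the Cauchy--Schwarz inequality gives \eqref{eq:helicity}.
\end{proof}

\begin{proposition}\label{prop:index}
For every $s\geq1$, the vector space of $C^2$ profiles has a subspace of codimension at most $Cs^2$ on which
$$\|j_{\chi'}\|_s\geq s\,\|j_\chi\|_s.$$
\end{proposition}

\begin{proof}
Let $E:=4(2+c)^4$. Consider the profiles for which $\beta$ is orthogonal to $V_{s,E}$. By Lemma \ref{lem:count}, they form a subspace of codimension at most $Cs^2$.

For such a profile put $D:=\|\alpha\|_s+\|\Lie_{R_s}\alpha\|_s$. Lemma \ref{lem:elliptic} gives
$$E\|\beta\|_s^2\leq\|d\beta\|_s^2+\|d^*\beta\|_s^2\leq D^2.$$
Combining this with \eqref{eq:helicity},
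$$\|\alpha\|_s^2=\|\beta\|_s^2+\|h\|_s^2\leq\frac{D^2}{E}+\frac{D^2}{\sqrt E}\leq\frac{2D^2}{\sqrt E}=\frac{D^2}{(2+c)^2}.$$
Thus $\|\Lie_{R_s}\alpha\|_s\geq(1+c)\|\alpha\|_s$, that is, $\|\Lie_R\alpha\|_s\geq s(1+c)\|j_\chi\|_s$. Since $s\geq1$, the claim follows from Lemma \ref{lem:lie}.
\end{proof}

\section{An exponentially small current}\label{sec:upper}

We apply Proposition \ref{prop:index} to profiles whose derivatives grow slowly. The flow need not act by isometries, so we need an interpolation inequality that allows exponential growth. We deduce it from Kolmogorov's inequality \cite{Ko}: if $m\geq2$ and $G\in C^m(\R)$ is bounded with bounded $m$-th derivative, then
\begin{equation}\label{eq:kolmogorov}
\|G'\|_\infty\leq2\,\|G\|_\infty^{1-1/m}\|G^{(m)}\|_\infty^{1/m}.
\end{equation}

\begin{lemma}\label{lem:interpolation}
There is a constant $C_1\geq1$, depending only on $c$, with the following property. Let $m\geq2$ and $a,\Xi>0$. Suppose that $F\in C^m(\R)$ satisfies
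$$|F(t)|\leq ae^{c|t|},\qquad|F^{(k)}(t)|\leq e^ma\,\Xi^ke^{c|t|}\quad(0\leq k\leq m).$$
Then $|F'(0)|\leq C_1(\Xi+m^{1/4})a$.
\end{lemma}

\begin{proof}
Let $e(t)$ be the constant multiple of $\int_\R\exp(it\nu-\nu^4)\,d\nu$ with $e(0)=1$. It is real and even. Shift the contour to $\operatorname{Im}\nu=c$ if $t\geq0$, and to $\operatorname{Im}\nu=-c$ if $t<0$. On these lines $\operatorname{Re}\nu^4\geq\frac12|\nu|^4-C$. Also $|\nu|^k\exp(-|\nu|^4/4)\leq m^{k/4}$ for $0\leq k\leq m$. Hence
$$|e^{(k)}(t)|\leq Cm^{k/4}\exp(-c|t|)\qquad(0\leq k\leq m).$$
By the Leibniz rule, the product $G(t):=F(t)e(t)$ satisfies
$$\|G\|_\infty\leq Ca,\qquad\|G^{(m)}\|_\infty\leq C\exp(m)\,a\,(\Xi+m^{1/4})^m.$$
Since $G'(0)=F'(0)$, the lemma follows from \eqref{eq:kolmogorov}.
\end{proof}

\begin{proposition}\label{prop:upper}
There is a constant $C_0$ with the following property. Let $m\geq4$ be an integer, put $\Xi:=4\pi m/T$, and suppose that
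\begin{equation}\label{eq:many}
N>C_0\Big(\frac m{T^2}+\frac1{\sqrt m}\Big).
\end{equation}
Then there is a profile $\chi$ of class $C^{m+1}$ with
$$\|\chi'\|_\infty=1,\qquad\|\chi^{(k+1)}\|_\infty\leq\Xi^k\quad(0\leq k\leq m),\qquad\|j_\chi\|\leq e^{-m}(mX)^C.$$
\end{proposition}

\begin{proof}
Consider the real trigonometric polynomials of period $T$ and degree at most $2m$ whose derivatives of orders $0,\dots,m+1$ vanish at $0$. Restrict them to $[0,T]$ and extend by zero. This gives a space $\mathcal F\subset C^{m+1}(\R)$ of dimension at least $(4m+1)-(m+2)\geq2m$. The frequencies of these polynomials are at most $\Xi$. By Bernstein's inequality, every $\chi\in\mathcal F^N$ satisfies $\|\chi^{(k+1)}\|_\infty\leq\Xi^k\|\chi'\|_\infty$ for $0\leq k\leq m$.

Put $s:=2C_1(\Xi+m^{1/4})$. The subspace in Proposition \ref{prop:index} has codimension at most $C(m^2/T^2+\sqrt m)$. For a suitable $C_0$, condition \eqref{eq:many} makes this less than $2mN$. So there is $\chi\in\mathcal F^N$ with $\|\chi'\|_\infty=1$ and
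\begin{equation}\label{eq:fast}
\|j_{\chi'}\|_s\geq sa,\qquad\text{where }a:=\|j_\chi\|_s.
\end{equation}

By Lemma \ref{lem:trace} and \eqref{eq:compare}, there is a positive number $B\leq(mX)^C$ with $\|j_{\chi^{(k)}}\|_s\leq B\Xi^k$ for $0\leq k\leq m$. Suppose that $a\geq e^{-m}B$. For any smooth $\gamma$ with $\|d\gamma\|_s\leq1$, the function $F(t):=j_\chi(\psi_t^*\gamma)$ then satisfies the hypotheses of Lemma \ref{lem:interpolation}, by \eqref{eq:derivative} and \eqref{eq:growth}. It follows that
$$|j_{\chi'}(\gamma)|=|F'(0)|\leq sa/2.$$
This contradicts \eqref{eq:fast}. Therefore $\|j_\chi\|\leq a<e^{-m}B$.
\end{proof}

\section{A polynomial lower bound}\label{sec:lower}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:lower}
Let $\chi$ be a profile of class $C^4$ with $\|\chi'\|_\infty=1$. Suppose that $M\geq X$ and that $\|\chi^{(k)}\|_\infty\leq M$ for $1\leq k\leq4$. Then $\|j_\chi\|\geq M^{-C}$.
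\end{proposition}

\subsection{Closed forms on the complement of the annuli}
We use Stokes' theorem in the following form.

\begin{lemma}\label{lem:stokes}
Let $\Theta$ be a closed $1$-form of class $C^1$ on $Y\setminus A$ such that $\Theta(R)$ is bounded. Then $\int_{Y\setminus A}\Theta(R)\,\mu=0$.
\end{lemma}

\begin{proof}
Choose $b_1\in C_c^\infty((-1,1))$ equal to $1$ near $0$, and $b_2\in C_c^\infty((-T,2T))$ equal to $1$ near $[0,T]$. For small $r>0$, define $\kappa_r:=1-b_1(p/r)b_2(t)$ in each tube \eqref{eq:tube}, and $\kappa_r:=1$ elsewhere. This function vanishes near $A$. Since $\Theta\wedge d\lambda=\Theta(R)\mu$, Stokes' theorem gives
$$\int_Y\kappa_r\Theta(R)\,\mu=\int_Yd\kappa_r\wedge\Theta\wedge\lambda=\int d\kappa_r\wedge\Theta\wedge dt+\int p\,d\kappa_r\wedge\Theta\wedge d\theta.$$
The last two integrals are over the tubes. The first vanishes, because $d\kappa_r\wedge\Theta$ is closed and has compact support in their interiors. Up to sign, the integrand of the second is
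$$p\,\partial_p\kappa_r\,\Theta(R)-p\,\partial_t\kappa_r\,\Theta(\partial_p).$$
This is bounded independently of $r$. Indeed, $p\,\partial_p\kappa_r$ is bounded, and $\partial_t\kappa_r$ is bounded and supported in a fixed compact subset of $Y\setminus A$. The integrand is supported in $\{|p|\leq r\}$, so letting $r\to0$ proves the lemma.
\end{proof}

\subsection{A weighted count of sheets}
Let $\chi$ and $M$ be as in Proposition \ref{prop:lower}, and suppose that $\|j_\chi\|\leq\eps$ for some $\eps\in(0,1]$. We call a quantity \emph{negligible} if its absolute value is at most $M^C\eps^{1/7}$.

We will use the following observation twice. Let $F$ be an $M^C$-Lipschitz function on a ball in $\R^3$ of radius $r\in[M^{-C},1]$. Suppose that
\begin{equation}\label{eq:weak}
\Big|\int F\varphi\Big|\leq M^C\eps\|\varphi\|_{C^3}
\end{equation}
for all test functions $\varphi$ supported in the ball. Then the value of $F$ at the center is negligible. To see this, take for $\varphi$ a nonnegative bump function of integral $1$ and radius $r\eps^{1/7}/2$. Its $C^3$ norm is at most $C(r\eps^{1/7})^{-6}$.

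\begin{lemma}\label{lem:W}
There are a $C^3$ function $W$ on $Y\setminus A$ with $RW$ bounded, a negligible number $\eps_1>0$, and a collection $\mathcal G$ of at most $M^C$ functions $G\in C^2([-1,1])$ with $|G''|\leq M^C$, such that:
\begin{enumerate}
\item For every $q\in Y\setminus A$ there are $G\in\mathcal G$ and $z\in[-1,1]$ with
$$|W(q)-G(z)|\leq\eps_1,\qquad|RW(q)-G'(z)|\leq\eps_1.$$
\item We have $\sup W-\inf W\geq1-2\eps_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: local functions.} Take a chart as in Lemma \ref{lem:sheets}, and put $\rho:=\eta/(10n)$. Choose $y_0\in[-\eta/2,\eta/2]$ at distance at least $2\rho$ from every $f_l(0)$. In the box
$$U:=\{|x|<\rho,\ |y|<\eta,\ |z|<\eta\}\supset Q_\rho,$$
no sheet meets the slab $\{|y-y_0|<\rho\}$.

Let $i(l)$ be the index of the annulus that contains $S_l$. Put $\sigma_l=1$ if $x$ increases along the oriented curves $\psi_t(\Lambda)$ on $S_l$, and $\sigma_l=-1$ otherwise. On $U$ define
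$$H_l(x,y):=\begin{cases}1&\text{if }y_0<f_l(x)<y,\\-1&\text{if }y<f_l(x)<y_0,\\0&\text{otherwise},\end{cases}$$
and
$$w:=\sum_l\sigma_l\,\chi_{i(l)}'(z-u_l(x))\,H_l,\qquad v:=\sum_l\sigma_l\,\chi_{i(l)}'(z-u_l(x))\,(y-f_l(x))\,H_l.$$
Both functions vanish on the slab, and $\partial_yv=w$. The function $w$ is $C^3$ on $U\setminus A$, because the $l$-th term vanishes near each point of $S_l\setminus A$. The functions $\partial_zv$ and $\partial_z^2v$ are $M^C$-Lipschitz on $U$. Since $u_l'=f_l$, away from the sheets we have
\begin{equation}\label{eq:horizontal}
\partial_y(\partial_z^kw)=0,\qquad(\partial_x+y\partial_z)(\partial_z^kw)=\partial_z^{k+1}v\qquad(k=0,1).
\end{equation}

\emph{Step 2: weak smallness.} For a test function $\Phi$ on $U$, the definitions give
$$\int w\,\partial_y\Phi=-\sum_l\sigma_l\iint\chi_{i(l)}'(z-u_l(x))\,\Phi(x,f_l(x),z)\,dx\,dz=-j_\chi(\Phi\,dx).$$
Let $b(y)$ be a bump function of integral $1$, supported in $\{|y-y_0|<\rho\}$ and bounded by $C/\rho$. Given a test function $\varphi$ on $U$, define a test function $\Phi$ on $U$ by
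$$\partial_y\Phi=\varphi-b(y)\int\varphi(x,y',z)\,dy'.$$
Then $\|\Phi\|_{C^1}\leq M^C\|\varphi\|_{C^1}$. As $w$ vanishes on the slab, $\int w\varphi=\int w\,\partial_y\Phi$. Hence
\begin{equation}\label{eq:wweak}
\Big|\int w\varphi\Big|\leq M^C\eps\|\varphi\|_{C^1}.
\end{equation}
Likewise $\int v\varphi=\int v\,\partial_y\Phi=-\int w\Phi$, so $v$ also satisfies \eqref{eq:wweak}. It follows that $\partial_zv$ and $\partial_z^2v$ satisfy \eqref{eq:weak}. They are therefore negligible on $Q_{\rho/2}$.

\emph{Step 3: reduction to functions of one variable.} Let $(x_1,y_1,z_1)\in Q_{\rho/4}$ lie on no sheet. There is a function $f$ with $f(x_1)=y_1$ and $|f'|\leq1$ whose graph avoids those of the $f_l$. One can take a convex combination of two consecutive $f_l$, or a translate of the first or last one, or a constant if there are no sheets.

Follow the Legendrian lift of this graph from $(x_1,y_1,z_1)$ to a point $(0,y_2,z_2)$. The path stays in $Q_{\rho/2}$ and avoids the sheets. By \eqref{eq:horizontal} and Step 2, both $w$ and $\partial_zw$ change by negligible amounts along it. The function
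$$G(z):=\sum_l\sigma_l\,\chi_{i(l)}'(z-u_l(0))\,H_l(0,y_2)$$
depends only on the position of $y_2$ among the numbers $f_l(0)$. So there are at most $n+1$ such functions, and each has $|G''|\leq nM$. We have shown that $(w,Rw)$ at $(x_1,y_1,z_1)$ differs negligibly from $(G(z_2),G'(z_2))$. By continuity, a conclusion of this form holds at every point of $Q_{\rho/4}\setminus A$.

\emph{Step 4: patching.} Choose at most $M^C$ of these charts, indexed by $a$, such that the cubes $Q^a_{\rho/8}$ cover $Y$. Let $w_a$ be the corresponding functions. Choose a smooth partition of unity $\zeta_a$, supported in the cubes $Q^a_{\rho/4}$, with $|d\zeta_a|\leq M^C$.

Coorient $\widehat A$ by the vectors $e_2\in\xi$ with $d\lambda(e_1,e_2)>0$, where $e_1$ is the oriented tangent vector of $\psi_t(\Lambda)$. On crossing the $i$-th annulus positively, $w_a$ jumps by $\chi_i'(t)$ and $Rw_a$ jumps by $\chi_i''(t)$. These jumps do not depend on the chart.

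Each point of $Q^a_{\rho/4}\cap Q^{a'}_{\rho/4}$ is the center of a ball of radius $\rho/C$ on which both $w_a$ and $w_{a'}$ are defined. On this ball, $w_a-w_{a'}$ and $R(w_a-w_{a'})$ extend continuously across the sheets, and so they are $M^C$-Lipschitz. They satisfy \eqref{eq:weak} by \eqref{eq:wweak}, since in both charts $\mu$ is Lebesgue measure and $R=\partial_z$. Hence both differences are negligible on $Q^a_{\rho/4}\cap Q^{a'}_{\rho/4}$.

Put $W:=\sum_a\zeta_aw_a$. Then $W-w_a$ and $RW-Rw_a$ are negligible on $Q^a_{\rho/4}\setminus A$, and (1) follows from Step 3. Finally, $|\chi_i'(t)|=1$ at some point of $A$. Some $w_a$ has a jump of size $1$ at that point, which gives (2).
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Suppose that $\|j_\chi\|\leq\eps$, where $\eps$ is a large negative power of $M$ to be determined. Let $W$, $\mathcal G$ and $\eps_1$ be given by Lemma \ref{lem:W}. We may assume that $\eps_1\leq1/4$. Consider the set
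$$Z:=\{W(q):q\in Y\setminus A,\ RW(q)=0\}\subset\R.$$

Every element of $Z$ is within $\eps_1$ of a number $G(z)$, where $G\in\mathcal G$ and $|G'(z)|\leq\eps_1$. Divide $[-1,1]$ into at most $3\eps_1^{-1/2}$ intervals of length at most $\eps_1^{1/2}$. If one of them contains a point with $|G'|\leq\eps_1$, then $G$ varies on it by at most $M^C\eps_1$, by Taylor's theorem. Thus $Z$ is covered by finitely many closed intervals of total length at most $M^C\eps_1^{1/2}$. For a suitable choice $\eps=M^{-C}$, this total length is less than $1/2$.

The set $Y\setminus A$ is connected, since $A$ is a disjoint union of annuli with boundary. By Lemma \ref{lem:W}(2), the range of $W$ is an interval of length at least $1/2$. So it contains a nonempty open interval $I$ disjoint from $Z$. Choose a nonzero, nonnegative function $b\in C_c^\infty(I)$, and define
$$\Theta:=\operatorname{sign}(RW)\,b(W)\,dW$$
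on $Y\setminus A$. The sign of $RW$ is locally constant on $W^{-1}(I)$, and $b(W)$ vanishes near every other point. So $\Theta$ is closed and of class $C^1$. The function $\Theta(R)=b(W)|RW|$ is bounded, nonnegative, and positive somewhere. This contradicts Lemma \ref{lem:stokes}.
\end{proof}

\section{The packing inequality}\label{sec:proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $K=K(\Lambda)$, and let $T>0$ be any number with $3T<\tau(\Lambda)$. It suffices to show that $T\leq C\sqrt{\log K/N}$.

Suppose that an integer $m\geq4$ satisfies \eqref{eq:many}, and let $\chi$ be the profile from Proposition \ref{prop:upper}. Proposition \ref{prop:lower} applies to it with $M=X+\Xi^3\leq(mX)^C$. Together they give
$$(mX)^{-C}\leq\|j_\chi\|\leq e^{-m}(mX)^C,$$
and so
\begin{equation}\label{eq:mbound}
m\leq C(\log m+\log X).
\end{equation}

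Now take $m:=\lceil C_2\log X\rceil$. Since $\log X\geq1$, we can choose the constant $C_2$ so large that $m\geq4$, that $C_0m^{-1/2}\leq1/2$, and that \eqref{eq:mbound} fails. Then \eqref{eq:many} fails too, so $N\leq C_0m/T^2+1/2$. As $N\geq1$, we obtain
\begin{equation}\label{eq:almost}
NT^2\leq2C_0m\leq C\log\big(K+e^T+1/T\big).
\end{equation}

If $T\leq N^{-1/2}$, we are done because $K\geq2$. Otherwise $1/T\leq N^{1/2}$. A closed curve in $Y$ of curvature at most $K$ has length at least $1/(CK)$, so $N\leq CK^2$ and $1/T\leq CK$. Then \eqref{eq:almost} gives $NT^2\leq C(\log K+T)$. Therefore
$$T\leq C\sqrt{\frac{\log K}N}+\frac CN\leq C'\sqrt{\frac{\log K}N}.\qedhere$$
\end{proof}

\subsection{Sharpness of the exponent}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Fix a chart in $Y$ containing a cube $Q_{2r}$ with $r\leq1$. Fix a Legendrian knot $\Lambda_0\subset Q_1$ in $(\R^3,dz-y\,dx)$, and let $\tau_0>0$ be the length of its shortest chord. For small $\delta>0$, consider the images of $\Lambda_0$ under the maps
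$$(x,y,z)\longmapsto(\delta x+a,\ \delta y+b,\ \delta^2z+b\delta x+d),$$
where $a,b\in3\delta\Z$, $d\in3\delta^2\Z$, and $|a|,|b|,|d|\leq r/2$. Each map multiplies the contact form by $\delta^2$. There are at least $\delta^{-4}/C$ images. They lie in $Q_r$, and each has length at most $C\delta$ and curvature at most $C/\delta$.

Images with different $(a,b)$ have disjoint projections to the $(x,y)$-plane. For two distinct images with the same $(a,b)$, any two points on a common vertical line, one on each image, are at least $\delta^2$ apart. A vertical segment of positive length from an image to itself has length at least $\tau_0\delta^2$. Finally, a Reeb trajectory starting in $Q_r$ stays in the chart for time $r$. So for small $\delta$ the images are disjoint, and their union has no chord shorter than $\min(1,\tau_0)\delta^2$.

Take $\delta$ to be a small constant multiple of $N^{-1/4}$, and keep $N$ of the images.
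\end{proof}

\subsection{Recurrence}

\begin{proof}[Proof of Corollary \ref{cor:recurrence}]
Write $\Gamma=\Gamma_N(\phi)$. For $0\leq k<N$, the first derivatives of $\phi^{\pm k}$ are bounded by $\Gamma$. By the chain rule, the second derivatives of $\phi^k$ are bounded by $C(\phi)N\Gamma^3$. So if the $N$ knots are disjoint, their union is a Legendrian link of complexity at most $C(\phi,\Lambda)N\Gamma^5$. The first claim now follows from Theorem \ref{thm:main}.

Suppose next that $\phi^*\lambda=\lambda$ and $\log\Gamma_N(\phi)=o(N)$. We may assume that $\eps<\tau(\Lambda)$. Since $\phi$ commutes with the flow, $\tau(\phi^k(\Lambda))=\tau(\Lambda)$ for all $k$. For large $N$, the first claim therefore gives $a<b$ and $|t|\leq\eps$ such that $\phi^b(\Lambda)$ meets $\psi_t(\phi^a(\Lambda))$. Then $\phi^{b-a}(\Lambda)$ meets $\psi_t(\Lambda)$. Applying this argument to the powers of $\phi$ gives arbitrarily large return times.
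\end{proof}

\end{document}
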